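\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\TT}{\mathcal T}

\title{Fractional clique decompositions via random cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for large $r$, every graph on $n$ vertices with minimum degree at least $(1-(2/3-o(1))/r)n$ has a fractional $K_r$-decomposition. The best previous bound, due to Montgomery, has $1/100$ in place of $2/3$, and a construction of Delcourt, Henderson, Lesgourgues and Postle shows that the constant cannot exceed $2\sqrt2-2\approx0.83$. We also show that the optimal constant exists as a limit, and that minimum degree $(1-1/(4r))n$ suffices for every $r\ge3$. For $k$-uniform hypergraphs we show that minimum codegree $(1-c_k/r^{k-1})n$ guarantees a fractional $K_r^{(k)}$-decomposition. With a theorem of Henderson and Postle, this yields exact decompositions under the codegree condition conjectured by Glock, K\"uhn and Osthus.
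\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Clique decompositions of graphs}
An \emph{$F$-decomposition} of a graph or hypergraph $G$ is a partition of $E(G)$ into copies of $F$. A \emph{fractional $F$-decomposition} gives non-negative weights to the copies of $F$ in $G$ so that the copies through any edge have total weight $1$. The \emph{fractional threshold} $\delta^*_F$ of a graph $F$ is the infimum of all $\delta$ such that every sufficiently large graph $G$ with $\delta(G)\ge\delta|G|$ has a fractional $F$-decomposition.

A graph $G$ is \emph{$F$-divisible} if $e(G)$ is a multiple of $e(F)$ and all degrees of $G$ are multiples of the greatest common divisor of the degrees of $F$. Wilson~\cite{Wilson} showed that large $F$-divisible complete graphs have $F$-decompositions. For dense graphs, the question reduces to its fractional version. This was discovered by Barber, K\"uhn, Lo and Osthus~\cite{BKLO}, and we use the following later form.

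\begin{theorem}[Glock, K\"uhn, Lo, Montgomery and Osthus~\cite{GKLMO}]\label{thm:GKLMO}
Let $F$ be a graph with chromatic number $r\ge3$, and let $\eps>0$. Every sufficiently large $F$-divisible graph $G$ with $\delta(G)\ge(\max\{\delta^*_{K_r},1-1/(r+1)\}+\eps)|G|$ has an $F$-decomposition.
\end{theorem}

Delcourt and Postle~\cite{DP} recently proved that $\delta^*_{K_3}=3/4$, as part of their proof of Nash-Williams' conjecture. No other value of $\delta^*_{K_r}$ with $r\ge3$ is known. After work of Yuster~\cite{Yuster} and Dukes~\cite{Dukes}, Barber, K\"uhn, Lo, Montgomery and Osthus~\cite{BKLMO} proved that $\delta^*_{K_r}\le1-1/(10^4r^{3/2})$. Montgomery~\cite{Mont} then obtained $\delta^*_{K_r}\le1-1/(100r)$. This has remained the best bound for $r\ge5$, while Zhang and Ge~\cite{ZG} showed that $\delta^*_{K_4}\le31/33$.

It was long believed that $\delta^*_{K_r}=1-1/(r+1)$. Delcourt, Henderson, Lesgourgues and Postle~\cite{DHLP} disproved this for all $r\ge4$, and showed that $\delta^*_{K_r}\ge1-(2\sqrt2-2+o(1))/r$. So for large $r$ the known bounds on $1-\delta^*_{K_r}$ differ by a factor of more than $80$. Our main result reduces this factor to less than $5/4$.

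\begin{theorem}\label{thm:main}
There is a constant $c_*$ with $2/3\le c_*\le2\sqrt2-2$ such that
\[
\delta^*_{K_r}=1-\frac{c_*+o(1)}{r}\qquad\text{as }r\to\infty .
\]
Moreover, for each $0<a<c_*$ there is an $r_0$ such that, for all $r\ge r_0$ and all $n$, every graph $G$ on $n$ vertices with $\delta(G)\ge(1-a/r)n$ has a fractional $K_r$-decomposition.
\end{theorem}

The upper bound on $c_*$ is that of~\cite{DHLP}. The lower bound and the existence of the limit are new. A separate short argument improves the earlier bounds for every $r\ge4$.

\begin{theorem}\label{thm:all}
For all $r\ge3$ and all $n$, every graph $G$ on $n$ vertices with $\delta(G)\ge(1-1/(4r))n$ has a fractional $K_r$-decomposition.
\end{theorem}

If the triangle result of~\cite{DP} is taken as an input, the same proof gives $\delta^*_{K_4}\le10/11$ (see the end of Section~\ref{sec:all}). Theorems~\ref{thm:GKLMO}--\ref{thm:all} have the following consequence.

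\begin{corollary}
Let $\eps>0$, let $F$ have chromatic number $r\ge3$, and let $G$ be an $F$-divisible graph on $n$ vertices, where $n$ is sufficiently large. Then $G$ has an $F$-decomposition in each of the following cases.
\begin{enumerate}[label=\rm(\roman*)]
\item $\delta(G)\ge(1-1/(4r)+\eps)n$.
\item $r$ is sufficiently large in terms of $\eps$, and $\delta(G)\ge(1-(2/3-\eps)/r)n$.
\end{enumerate}
\end{corollary}

We have not been able to determine $c_*$. Our proof identifies it with the extremal constant of a problem about random sets in which $r$ does not appear. There the construction of~\cite{DHLP} becomes an example on two points, and we expect this example to be the worst one.

\begin{conjecture}
$c_*=2\sqrt2-2$.
\end{conjecture}

\subsection{Clique decompositions of hypergraphs}
Write $K_r^{(k)}$ for the complete $k$-uniform hypergraph (or \emph{$k$-graph}) on $r$ vertices. The \emph{minimum codegree} $\delta_{k-1}(G)$ of a $k$-graph $G$ is the least number of edges containing a set of $k-1$ vertices, and $\delta^*_{K_r^{(k)}}$ is defined using this parameter. It was shown in~\cite{BKLMO} that
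\begin{equation}\label{eq:old}
\delta_{k-1}(G)\ge(1-\delta)n,\qquad \delta:=\frac{k!}{2^{k+3}k^2r^{2k-1}},\qquad n=|G|>1/\delta
\end{equation}
guarantees a fractional $K_r^{(k)}$-decomposition. Delcourt, Lesgourgues and Postle~\cite{DLP} lowered the exponent $2k-1$ to $k-1+\eps$, for any $\eps>0$. We remove the $\eps$.

\begin{theorem}\label{thm:hyper}
For each $k\ge3$ there is a $c_k>0$ such that, for all $r>k$ and $n\ge k$, every $k$-graph $G$ on $n$ vertices with $\delta_{k-1}(G)\ge(1-c_k/r^{k-1})n$ has a fractional $K_r^{(k)}$-decomposition.
\end{theorem}

A $k$-graph is \emph{$K_r^{(k)}$-divisible} if, for $0\le i<k$, the degree of every $i$-set is a multiple of $\binom{r-i}{k-i}$. Henderson and Postle~\cite{HP} proved that for each $k\ge3$ there is a $c>0$ with the following property. For all $r>k$ and $\eps>0$, every sufficiently large $K_r^{(k)}$-divisible $k$-graph $G$ with
\[
\delta_{k-1}(G)\ge\max\Big\{\delta^*_{K_r^{(k)}}+\eps,\ 1-c\Big/\tbinom{r}{k-1}\Big\}|G|
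\]
has a $K_r^{(k)}$-decomposition. Hence we obtain the following statement, which was conjectured by Glock, K\"uhn and Osthus~\cite[Conjecture~4.4]{GKO} and is called the hypergraph Nash-Williams conjecture in~\cite{HP}.

\begin{corollary}
For each $k\ge3$ there is a $c'_k>0$ such that, for all $r>k$, every sufficiently large $K_r^{(k)}$-divisible $k$-graph $G$ with $\delta_{k-1}(G)\ge(1-c'_k/r^{k-1})|G|$ has a $K_r^{(k)}$-decomposition.
\end{corollary}

There are $K_r^{(k)}$-free $k$-graphs with minimum codegree $(1-O_k(\log r/r^{k-1}))n$ (see~\cite{HP}). So the exponent $k-1$ is best possible, although a logarithmic gap remains.

\subsection{Related ideas and organisation of the paper}
Like Montgomery~\cite{Mont}, we obtain fractional decompositions from random cliques. Passing to a random set of vertices and then correcting an almost decomposition is the strategy of~\cite{DLP}. We make the correction using Farkas' lemma, which is also the starting point of~\cite{DP}.

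The existence of a random set with given one- and two-point probabilities is known in statistical physics as the \emph{realisability problem}. The inclusion--exclusion construction of Ambartzumian and Sukiasian~\cite{AS} (see also~\cite{KLS}), whose discrete counterpart is Shearer's measure~\cite{Shearer}, corresponds to the constant $1/e$ in place of our $2/3$. Our construction either selects a vertex or raises the weights of the vertices that conflict with it, and in this it resembles the process of Martinsson and Steiner~\cite{MS}. The repeated thinning in Section~\ref{sec:hyper} follows the pattern of Alon's splitting argument~\cite{Alon}. Section~\ref{sec:all} rescales edge weights; a scaling method has also been used for random hypergraphs by Tran~\cite{Tran}.

Section~\ref{sec:sketch} outlines the arguments. Section~\ref{sec:sample} reduces the problem to small host graphs. Theorem~\ref{thm:hyper} is proved in Section~\ref{sec:hyper} and Theorem~\ref{thm:all} in Section~\ref{sec:all}. The proof of Theorem~\ref{thm:main} occupies Sections~\ref{sec:real} and~\ref{sec:main}, and does not use Sections~\ref{sec:hyper} and~\ref{sec:all}.

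\subsection{Notation}
We regard cliques as sets of vertices. A \emph{$q$-random} set contains each vertex independently with probability $q$. A $k$-graph is \emph{$L$-bounded} if, for $1\le j<k$, every $j$-set lies in at most $L^{k-j}$ edges.

A function on $\binom Vk$ is \emph{$r$-decomposable} if it is a non-negative linear combination of indicator functions of families $\binom Kk$ with $|K|=r$. These functions form a closed convex cone, which also contains the indicator of $\binom Kk$ when $|K|>r$. A $k$-graph $G$ has a fractional $K_r^{(k)}$-decomposition exactly when $\one_{E(G)}$ is $r$-decomposable. An \emph{$\eta$-almost decomposition} of $G$ is an $r$-decomposable function which vanishes outside $E(G)$ and takes values in $[1-\eta,1]$ on $E(G)$.

For $w:E(G)\to\R$, let $w(G)$ be the total weight and let $w(K)$ be the weight of the edges inside $K$. By Farkas' lemma, if $G$ has no fractional $K_r^{(k)}$-decomposition, then there is a $w$ with
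\begin{equation}\label{eq:farkas}
w(G)<0\qquad\text{and}\qquad w(K)\ge0\ \text{ for every clique $K$ with }|K|\ge r.
\end{equation}

A \emph{system} $(\mu,h)$ on a finite set $V$ consists of \emph{masses} $\mu_v\ge0$ and a symmetric matrix of \emph{conflicts} $h_{uv}\in[0,1]$ with $h_{vv}=1$ for all $v$. We always write $g_{uv}:=1-h_{uv}$, and similarly $g'$ for $1-h'$ and so on. Let
\[
\Delta(\mu,h):=\max_{u\in V}\sum_{v\in V}h_{uv}\mu_v ,
\]
and let $\lambda(\mu,h)$ be the spectral radius of the matrix $(h_{uv}\mu_v)$. This equals the largest eigenvalue of $(\sqrt{\mu_u}\,h_{uv}\sqrt{\mu_v})$, and it is at most $\Delta(\mu,h)$. The system is \emph{realisable} if there is a random set $S\subseteq V$ with
\[
\P(v\in S)=\mu_v\qquad\text{and}\qquad\P(u,v\in S)=\mu_u\mu_vg_{uv}
\]
for all distinct $u,v$. The \emph{conflict matrix} of a graph has $h_{uv}=0$ if $uv$ is an edge and $h_{uv}=1$ otherwise.

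\section{Sketch of proof}\label{sec:sketch}

A fractional $K_r$-decomposition amounts to a random clique of size at least $r$ which contains all edges with the same probability. Let $h$ be the conflict matrix of a graph with minimum degree $(1-c/r)n$, and give every vertex mass $r/n$. Then $\Delta(\mu,h)=c$, and a realisation of $(\mu,h)$ is a random clique with the right edge probabilities and expected size $r$. This suggests the definition
\begin{equation}\label{eq:cstar}
c_*:=\sup\{c:\text{every system with $\Delta(\mu,h)\le c$ is realisable}\}.
\end{equation}
There are two tasks: to show that $c_*\ge2/3$, and to control the size of the clique.

For the first, suppose for illustration that $\sum_vh_{uv}\mu_v=c$ for all $u$. With a very small probability we select a vertex $x$, remove the mass in conflict with $x$, and realise the rest by induction. In the remaining case we must adjust the system so that the one- and two-point probabilities are correct on average. This adjustment has two effects. Masses decrease at rate $1-c$, which lowers $\Delta$ at rate $c(1-c)$. On the other hand, two vertices which both conflict with $x$ are removed together, and to offset this positive correlation we must add conflict between them. This raises $\Delta$ at rate at most $c^2$. So $\Delta$ decreases if $c<1/2$, and an extremal argument completes the induction.

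To reach $2/3$, we use the room created when $x$ is selected. A vertex which has lost some of its conflicts can take on new ones, so part of the added conflict can be placed in that outcome instead. An inequality between edge and triangle densities shows that on average at most $c^2/2$ is left, and $c^2/2<c(1-c)$ when $c<2/3$. Since the saving holds only on average, we track $\lambda$ rather than $\Delta$.

For the second task, we first pass to a random subgraph on about $r^{5/4}$ vertices. There every vertex has mass about $r^{-1/4}$, so we can perturb the masses noticeably in the direction of any given clique. Comparing such perturbations shows that cliques which are too small can be avoided.

For hypergraphs, we thin the vertex set repeatedly, so that the complement becomes sparser at each step. Vertices whose degrees do not drop as expected are deleted. This causes very small errors in the $k$-point probabilities. The errors are local, and we cancel them exactly by independent local gadgets.

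\section{Passing to a random set of vertices}\label{sec:sample}

Fix $k\ge2$ and write $\ell^+:=\ell+4k\ell^{3/4}$. The following moment bound shows that boundedness is inherited by random subsets.

\begin{proposition}\label{prop:conc}
Let $H$ be an $L$-bounded $k$-graph, let $Y\subseteq V(H)$ be $q$-random, and suppose that $\ell:=qL\ge3$. Let $T,U\subseteq V(H)$ with $1\le|T|<k$ and $|U|\le k$. Let $Z_T$ be the number of edges $e\supseteq T$ with $e\setminus T\subseteq Y$. Then
\[
\P\big(Z_T>(\ell^+)^{k-|T|}\ \big|\ U\subseteq Y\big)\le e^{-\sqrt\ell/2}.
\]
\end{proposition}

\begin{proof}
Let $s:=k-|T|$ and $t:=\lceil\ell^{3/4}\rceil$. The conditional expectation of $Z_T^t$ is the sum of $q^{|(e_1\cup\dots\cup e_t)\setminus(T\cup U)|}$ over all sequences of edges $e_1,\dots,e_t\supseteq T$. Given $e_1,\dots,e_{i-1}$, the set $W:=(U\cup e_1\cup\dots\cup e_{i-1})\setminus T$ has size at most $kt$. At most $(kt)^jL^{s-j}$ edges $e_i\supseteq T$ have exactly $j$ vertices in $W$, and each contributes a further factor $q^{s-j}$. As $\sum_{j=0}^s(kt)^j\ell^{s-j}\le(\ell+kt)^s$, the expectation is at most $(\ell+kt)^{st}$. Since $\ell^+\ge(1+\ell^{-1/4})(\ell+kt)$, Markov's inequality bounds the probability by $(1+\ell^{-1/4})^{-t}\le e^{-\sqrt\ell/2}$.
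\end{proof}

\begin{lemma}\label{lem:sample}
Let $0<a,\gamma\le1$ and $0<\eps\le1/2$, and let $r$ be sufficiently large in terms of $k,a,\gamma,\eps$. Suppose that every $k$-graph $J$ with $\big||J|-r^{1+\gamma}\big|\le\eps r^{1+\gamma}$ whose complement is $(1+\eps)ar^\gamma$-bounded has an $(r^{-k}/2)$-almost decomposition. Then every $k$-graph $G$ on $n\ge r^2$ vertices with $\delta_{k-1}(G)\ge(1-(a/r)^{k-1})n$ has a fractional $K_r^{(k)}$-decomposition.
\end{lemma}

\begin{proof}
Let $\eta:=r^{-k}$ and $L:=an/r\ge a\sqrt n$. For $1\le j<k$, every $j$-set lies in at most $(a/r)^{k-1}n^{k-j}\le L^{k-j}$ non-edges of $G$. Suppose that $w$ satisfies~\eqref{eq:farkas}, and let $w^+$ and $w^-$ be its positive and negative parts.

Form $G'$ from $G$ by deleting each edge of positive weight independently with probability $2\eta$. By Markov's inequality, with probability at least $\eta$ we have
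\begin{equation}\label{eq:wplus}
w^+(G')\le(1-\eta)w^+(G).
\end{equation}
The expected number of deleted edges containing a given $j$-set is at most $2\eta n^{k-j}\le(2/r)(n/r)^{k-j}$. By Chernoff's bound, the actual number exceeds $\eps L^{k-j}/2$ with probability at most $e^{-\eps L/2}$. Since $kn^ke^{-\eps L/2}<\eta$, we can fix $G'$ so that~\eqref{eq:wplus} holds and the complement $H$ of $G'$ is $(1+\eps/2)L$-bounded.

Let $Y\subseteq V(G)$ be $q$-random, where $q:=r^{1+\gamma}/n$. Put $\ell:=(1+\eps/2)ar^\gamma$, so that $\ell^+\le(1+\eps)ar^\gamma$. Call $Y$ \emph{good} if $G'[Y]$ satisfies the conditions on $J$ in the statement. Condition on $e\subseteq Y$ for some $e\in E(G')$. The size of $Y$ is out of range with probability $e^{-\Omega(r)}$. The expected number of sets $T\subseteq Y$ with $|T|<k$ is at most $k(r^2+k)^k$, and $Z_T$ is independent of $Y\cap T$. So Proposition~\ref{prop:conc} gives
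\[
\P(Y\text{ is not good}\mid e\subseteq Y)\le e^{-\Omega(r)}+k(r^2+k)^ke^{-\sqrt\ell/2}\le\eta/2 .
\]

Let $f_Y$ be an $(\eta/2)$-almost decomposition of $G'[Y]$ if $Y$ is good, and let $f_Y:=0$ otherwise. Then $f:=q^{-k}\E f_Y$ is an $\eta$-almost decomposition of $G'$. As $f$ is a non-negative combination of $r$-cliques of $G$, \eqref{eq:farkas} and~\eqref{eq:wplus} give the contradiction
\[
0\le\sum_{e\in E(G)}w(e)f(e)\le w^+(G')-(1-\eta)w^-(G)\le(1-\eta)w(G)<0.\qedhere
\]
\end{proof}

\section{Decomposing hypergraphs}\label{sec:hyper}

\subsection{Basic tools}
Our gadget changes the probability of one set without affecting any of its proper subsets.

\begin{proposition}\label{prop:gadget}
Let $T$ be a non-empty finite set, let $1/2\le\theta<1$ and let $|\beta|\le(1-\theta)^{|T|}$. There is a random set $A\subseteq T$ with $\P(U\subseteq A)=\theta^{|U|}$ for all $U\subsetneq T$ and $\P(A=T)=\theta^{|T|}+\beta$.
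\end{proposition}

\begin{proof}
Set $\P(A=W):=\theta^{|W|}(1-\theta)^{|T\setminus W|}+(-1)^{|T\setminus W|}\beta\ge0$. For $U\subsetneq T$, the terms involving $\beta$ cancel when we sum over all $W\supseteq U$.
\end{proof}

Call a random set $X\subseteq V$ \emph{$D$-local} if there is a graph on $V$ of maximum degree at most $D-1$ such that the events $\{v\in X\}$ are mutually independent as $v$ ranges over any independent set of this graph. For such $X$ and $t>0$, an inequality of Janson~\cite[Theorem~2.1]{Janson} gives
\begin{equation}\label{eq:janson}
\P(|X|\le\E|X|-t)\le\exp\big(-2t^2/(D|V|)\big).
\end{equation}

\subsection{Thinning without error}

\begin{lemma}\label{lem:thin}
Let $L$ be sufficiently large in terms of $k$. There is a $q=q(k,L)\ge(1-1/L)L^{-1/2}$ such that every $L$-bounded $k$-graph $H$ has a random set of vertices $X$ with the following properties.
\begin{enumerate}[label=\rm(\roman*)]
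\item $\P(U\subseteq X)=q^{|U|}$ whenever $|U|\le k$.
\item $H[X]$ is always $(\sqrt L)^+$-bounded.
\item $X$ is $kL^{2k^2}$-local.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell:=\sqrt L$ and let $Y\subseteq V(H)$ be $L^{-1/2}$-random. Call a vertex $v$ \emph{heavy} if $Z_T>(\ell^+)^{k-|T|}$ for some $T\ni v$ with $|T|<k$, where $Z_T$ is as in Proposition~\ref{prop:conc}. Let $Y'$ be the set of vertices of $Y$ that are not heavy. Then $H[Y']$ is $\ell^+$-bounded. At most $2^kL^{k-1}$ sets $T\ni v$ are contained in an edge. So, for $|U|\le k$, Proposition~\ref{prop:conc} gives
\[
\P(U\subseteq Y')=L^{-|U|/2}\pi(U),\qquad\text{where}\quad1\ge\pi(U)\ge1-\eta,\quad\eta:=k2^kL^{k-1}e^{-L^{1/4}/2}.
\]
For $1\le|T|\le k$, let $\alpha(T):=\sum_{U\subseteq T}(-1)^{|T\setminus U|}\log\pi(U)$. Then $|\alpha(T)|\le2^{k+1}\eta$ and
\begin{equation}\label{eq:mobius}
\log\pi(U)=\sum_{\emptyset\ne T\subseteq U}\alpha(T).
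\end{equation}

Let $B(v)$ consist of $v$ and all vertices sharing an edge with $v$. Whether $v\in Y'$ is determined by $Y\cap B(v)$. Let $\Gamma$ be the graph joining distinct $u,v$ when $B(u)\cap B(v)\neq\emptyset$; it has maximum degree at most $L^{2k}$. Let $\TT$ be the family of non-empty sets of size at most $k$ that are connected in $\Gamma$. Each vertex $v$ lies in some number $m_v\le M:=L^{2k^2}$ of members of $\TT$.

Suppose that $T$ splits into non-empty parts $T_1,T_2$ with no edge of $\Gamma$ between them. Then $\pi(U)=\pi(U\cap T_1)\pi(U\cap T_2)$ for all $U\subseteq T$, and so $\alpha(T)=0$. Thus only members of $\TT$ contribute to~\eqref{eq:mobius}.

Let $\theta:=1-1/(LM)$. For each $T\in\TT$, take an independent random set $A_T\subseteq T$ from Proposition~\ref{prop:gadget} with $\beta:=\theta^{|T|}(e^{-\alpha(T)}-1)$. This is possible because $|\beta|\le2^{k+2}\eta\le(LM)^{-k}$. For each vertex $v$, toss a further independent coin with success probability $\theta^{M-m_v}$. Let $X$ consist of those $v\in Y'$ whose coin succeeds and which lie in $A_T$ for all $T\in\TT$ with $v\in T$. For $|U|\le k$, \eqref{eq:mobius} gives
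\[
\P(U\subseteq X)=L^{-|U|/2}\pi(U)\,\theta^{M|U|}\prod_{T\in\TT:\,T\subseteq U}e^{-\alpha(T)}=(L^{-1/2}\theta^M)^{|U|}.
\]
As $\theta^M\ge1-1/L$, this proves (i). Property (ii) holds since $X\subseteq Y'$. Finally, if $u$ and $v$ lie in no common member of $\TT$, then the events $\{u\in X\}$ and $\{v\in X\}$ depend on disjoint sets of our independent choices. This gives (iii).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hyper}}
Fix $L_*$ sufficiently large in terms of $k$, and let
\[
M_*:=L_*^{k-1},\qquad b:=2^{-M_*-1},\qquad a:=b/12,\qquad\gamma:=1/(10k^2).
\]
We verify the hypothesis of Lemma~\ref{lem:sample} with $\eps=1/2$ for all large $r$. So let $J$ be a $k$-graph with $|J|\ge r^{1+\gamma}/2$ whose complement $H$ is $L_0$-bounded, where $L_0:=br^\gamma/8$.

Put $X_0:=V(J)$. As long as $L_i\ge L_*$, apply Lemma~\ref{lem:thin} to $H[X_i]$ to obtain $X_{i+1}$, and set
\[
q_i:=q(k,L_i),\qquad L_{i+1}:=(\sqrt{L_i})^+=\sqrt{L_i}\,(1+4kL_i^{-1/8})\le L_i/2.
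\]
The numbers $L_i$ and $q_i$ are not random. Let $s$ be the first index with $L_s<L_*$. We have $q_i\ge(1-5kL_i^{-1/8})L_{i+1}/L_i$, and $\sum_{i<s}5kL_i^{-1/8}\le1/2$ since $L_*$ is large. Hence $q_0\cdots q_{s-1}\ge1/(2L_0)$.

Each vertex $v$ of $H[X_s]$ has degree $d_v\le M_*$. In a final step, for each edge $e$ of $H[X_s]$ take an independent set $A_e\subseteq e$ from Proposition~\ref{prop:gadget} with $\theta=1/2$ and $\beta=-2^{-k}$. Let $S$ consist of those $v\in X_s$ which lie in $A_e$ for all $e\ni v$ and which pass a further independent test with success probability $2^{d_v-M_*}$. Since $A_e\ne e$ always, $S$ is a clique of $J$. Given $X_s$, the set $S$ is $kM_*$-local, and it contains each vertex of $X_s$ with probability $2^{-M_*}$ and each edge of $J[X_s]$ with probability $2^{-kM_*}$. Therefore every $e\in E(J)$ satisfies
\[
\P(e\subseteq S)=p^k,\qquad\text{where}\quad p:=2^{-M_*}q_0\cdots q_{s-1}\ge b/L_0=8r^{-\gamma}.
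\]

It remains to bound the size of $S$. Note that $p|J|\ge4r$. There are at most $\log_2r$ steps. Each is $r^{1/4}$-local and keeps each vertex with probability at least $r^{-\gamma}$. By~\eqref{eq:janson}, a step applied to at least $r$ vertices keeps at least $1-r^{-\gamma}$ times the expected number, except with probability at most $\exp(-2r^{3/4-4\gamma})\le\exp(-r^{3/5})$. If no step fails in this way, then all our sets have size at least $(1-r^{-\gamma})^{\log_2r}p|J|\ge r$. So $\P(|S|<r)\le e^{-\sqrt r}$, and
\[
f(e):=p^{-k}\,\P(e\subseteq S,\ |S|\ge r)
\]
is an $(r^{-k}/2)$-almost decomposition of $J$, as required.

Finally, let $G$ be as in the theorem, with $c_k\le a^{k-1}$. Since $\delta_{k-1}(G)\le n-1$, we have $n\ge r^{k-1}/c_k\ge r^2$. So Lemma~\ref{lem:sample} applies when $r$ is large. If $c_k$ is small enough, then~\eqref{eq:old} covers the finitely many remaining values of $r$.\qed

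\section{Fractional $K_r$-decompositions when $\delta(G)\ge(1-1/(4r))n$}\label{sec:all}

We use induction on $r$, passing to the neighbourhood of a vertex. For this we first reweight the system so that its triangles, with product weights, cover the pairs in the correct proportions. In this section all systems have total mass $1$.

\begin{lemma}\label{lem:scale}
Suppose that $0<d<1$ and $0<D<1/2$ satisfy
\begin{equation}\label{eq:dD}
(1-d)(1-2D)\big(\sqrt{1-2D}+2D\big)>(1-D)^2 .
\end{equation}
If $\Delta(\mu,h)\le d$, then there are a system $(\nu,h')$ on the same set with $\Delta(\nu,h')\le D$ and a constant $C>0$ such that, for all $u,v$,
\begin{equation}\label{eq:scale}
\sum_x\nu_x\nu_u\nu_v\,g'_{xu}g'_{xv}g'_{uv}=C\mu_u\mu_vg_{uv}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\nu$ be a probability vector and let $h'$ be a symmetric matrix with entries in $[0,1]$, with no condition on its diagonal. Define
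\begin{gather*}
h^*:=\frac{D}{\max\{D,\Delta(\nu,h')\}}\,h',\qquad d_u:=\sum_vh^*_{uv}\nu_v\le D,\\
b_u:=\sqrt{1-2d_u},\qquad c_{uv}:=\sum_x\nu_xg^*_{xu}g^*_{xv}.
\end{gather*}
Then $c_{uv}\ge1-d_u-d_v\ge b_ub_v>0$. Map $(\nu,h')$ to the pair consisting of the probability vector proportional to $(\mu_u/b_u)$ and the matrix $(1-g_{uv}b_ub_v/c_{uv})$. This is a continuous map from a compact convex set to itself, so it has a fixed point by Brouwer's theorem. At the fixed point, with $Z:=\sum_u\nu_ub_u$, we have
\[
\nu_ub_u=Z\mu_u\qquad\text{and}\qquad g'_{uv}c_{uv}=g_{uv}b_ub_v .
\]
In particular $h'_{vv}=1$. If $\Delta(\nu,h')\le D$, then $h^*=h'$ and~\eqref{eq:scale} holds with $C=Z^2$.

Otherwise $d_z=D$ for some $z$. Let $s:=\sqrt{1-2D}$ and $\theta:=\sum_u\nu_ud_u/D$, and put
\[
\tau:=\sum_{x,v}\nu_x\nu_v\,g^*_{zx}g^*_{zv}g^*_{xv}=\sum_v\nu_vg^*_{zv}c_{zv}.
\]
By concavity $b_u\ge1-(1-s)d_u/D$, so $Z\ge1-(1-s)\theta$. Since $g^*\ge g'$,
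\[
\tau\ge b_z\sum_v\nu_vb_vg_{zv}=sZ\sum_v\mu_vg_{zv}\ge s(1-d)\big(1-(1-s)\theta\big).
\]
On the other hand, $(1-D)^2-\tau=\sum_{x,v}\nu_x\nu_vg^*_{zx}g^*_{zv}h^*_{xv}$. This is non-negative, and it is at least $\theta D-2D^2$ because $g^*_{zx}g^*_{zv}\ge1-h^*_{zx}-h^*_{zv}$. Hence
\[
s(1-d)\big(1-(1-s)\theta\big)+D\max\{\theta-2D,0\}\le(1-D)^2 .
\]
As $s(1-s)=2Ds/(1+s)\le D$, the left side is smallest when $\theta=2D$. There it equals the left side of~\eqref{eq:dD}, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Let $P(r,d)$ be the statement that $uv\mapsto\mu_u\mu_vg_{uv}$ is $r$-decomposable whenever $\Delta(\mu,h)\le d$. Taking uniform masses and the conflict matrix of $G$, we see that it suffices to prove $P(r,1/(4r))$. Note that $P(2,d)$ is trivial for all $d$.

We claim that, for $r\ge3$, \eqref{eq:dD} and $P(r-1,D/(1-D))$ together imply $P(r,d)$. Take $(\nu,h')$ from Lemma~\ref{lem:scale} and write $t(uv)$ for the left side of~\eqref{eq:scale}. For each $x$, the masses $\nu_vg'_{xv}$ have total at least $1-D$. After normalising them we obtain, with $h'$, a system with $\Delta\le D/(1-D)$. So
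\[
f_x(uv):=\nu_x\nu_u\nu_v\,g'_{xu}g'_{xv}g'_{uv}
\]
is $(r-1)$-decomposable, using cliques which avoid $x$. Add $x$ to each of these cliques, and sum over all $x$. A pair $uv$ receives weight $t(uv)$ in total from the vertices $x\notin\{u,v\}$. From $x=u$ it receives $\sum_yf_u(vy)/(r-2)=t(uv)/(r-2)$, and likewise from $x=v$. Thus $t$ is $r$-decomposable, and the claim follows from~\eqref{eq:scale}.

Direct calculation shows that~\eqref{eq:dD} holds for $(d,D)=(1/11,1/6)$ and for $(d,D)=(1/16,1/12)$. These give $P(3,1/11)$ and then $P(4,1/16)$. For $r\ge5$, take $D:=1/(4r-3)\le1/17$ and $d:=1/(4r)=D/(1+3D)$, so that $D/(1-D)=1/(4(r-1))$. Since $\sqrt{1-2D}\ge1-D-D^2/2-D^3$, condition~\eqref{eq:dD} follows from
\[
(1-4D^2)(1+D-D^2/2-D^3)-(1+3D)(1-D)^2\ge D^2/2-8D^3>0.\qedhere
\]
\end{proof}

Delcourt and Postle~\cite{DP} proved that every graph $G$ with $\delta(G)\ge3|G|/4$ has a fractional $K_3$-decomposition. This implies $P(3,1/5)$: replace each $v$ by an independent set of size $\lfloor\mu_vn\rfloor$, join pairs from different sets independently with probability $g_{uv}$, and let $n\to\infty$. Starting the induction there shifts it by one step, and gives $P(4,1/11)$ and $P(r,1/(4r-4))$ for all $r\ge5$.

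\section{Random sets with prescribed pair probabilities}\label{sec:real}

The following result is the main step in the proof of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:real}
Every system with $\lambda(\mu,h)\le2/3$ is realisable.
\end{theorem}

We need a weighted form of an inequality of Bollob\'as~\cite{Boll}. We include the usual symmetrisation proof.

\begin{lemma}\label{lem:boll}
Let $g$ be a symmetric matrix on $V$ with entries in $[0,1]$ and zero diagonal. If $u,v,x$ are independent samples from a probability vector $\pi$ on $V$, then
\[
\E[g_{uv}]-\tfrac34\,\E[g_{uv}g_{xu}g_{xv}]\le\tfrac12 .
\]
\end{lemma}

\begin{proof}
The left side is affine in each off-diagonal entry of $g$, so we may assume that $g$ is the adjacency matrix of a graph. Choose a maximising $\pi$ with smallest support, and consider moving mass between two vertices $i,j$ of the support. If $g_{ij}=0$, then the left side changes affinely, and we could shrink the support. So the support is a clique. The left side now changes as an affine function of $\pi_i\pi_j$. The slope must be positive, as otherwise we could again shrink the support, and so $\pi_i=\pi_j$. Thus $\pi$ is uniform on a clique, of size $m$ say. The left side then equals $\frac12-\frac14(1-2/m)(1-3/m)\le\frac12$.
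\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Associate with a system its \emph{moment vector} $M$, with coordinates $M(v):=\mu_v$ and $M(uv):=\mu_u\mu_vg_{uv}$ for $u\ne v$. The moment vectors of random subsets of $V$ form a polytope $\mathcal P$. Since $\mathcal P$ is closed, it suffices to fix $c<2/3$ and treat systems with $\lambda(\mu,h)\le c$. We use induction on $|V|$, the case $V=\emptyset$ being trivial.

The set $\mathcal X$ of such systems on $V$ is compact, since $\mu_v\le\lambda(\mu,h)$ for all $v$. Suppose that one of them is not realisable. Then there is an affine function $F$ which is non-negative on $\mathcal P$ and negative at its moment vector. Choose $(\mu,h)\in\mathcal X$ whose moment vector $M$ minimises $F$, so that $F(M)<0$.

By induction all masses are positive. Also the graph of pairs with $h_{uv}>0$ is connected, since otherwise we could realise its components independently. Write $\int_v\phi_v$ for $\sum_v\mu_v\phi_v$. By the Perron--Frobenius theorem, $\lambda:=\lambda(\mu,h)>0$ is a simple eigenvalue, and there is a positive vector $\psi$ with
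\begin{equation}\label{eq:perron}
\int_vh_{uv}\psi_v=\lambda\psi_u\qquad\text{for all }u .
\end{equation}

\medskip\noindent\emph{Step 1: selecting a vertex.}
For $x,u,v\in V$, let
\[
b_x(u,v):=\frac1\lambda\int_yh_{xy}h_{yu}h_{yv}\min\{1,\psi_y/\psi_x\}.
\]
By~\eqref{eq:perron}, $0\le b_x(u,v)\le1$. So we may define a system $(\mu^x,h^x)$ by
\[
\mu^x_v:=\mu_vg_{xv},\qquad g^x_{uv}:=g_{uv}\big(1-b_x(u,v)\big).
\]
We have $h^x_{uv}\le h_{uv}+b_x(u,v)$. Using~\eqref{eq:perron} twice, for every $u$ we get
\[
\sum_vh^x_{uv}\mu^x_v\psi_v\le\lambda\psi_u-\int_vh_{uv}h_{xv}\psi_v+\frac1\lambda\int_yh_{xy}h_{yu}\int_vh_{yv}\psi_v=\lambda\psi_u .
\]
Hence $\lambda(\mu^x,h^x)\le\lambda\le c$. As $\mu^x_x=0$, this system is realisable by induction. Adding $x$ to a realisation gives a vector $M_x\in\mathcal P$ with
\begin{align*}
M_x(v)&=\mu_vg_{xv}+\one_{\{x=v\}},\\
M_x(uv)&=M(uv)\,g_{xu}g_{xv}\big(1-b_x(u,v)\big)+g_{uv}\big(\mu_v\one_{\{x=u\}}+\mu_u\one_{\{x=v\}}\big).
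\end{align*}

\medskip\noindent\emph{Step 2: adjusting the system.}
We move $M$ in the direction $M':=\int_x\psi_x^2\,(M-M_x)$. Since $F(M)<0\le F(M_x)$ for all $x$, the derivative of $F$ in this direction is negative. Define
\[
\gamma_v:=\int_xh_{vx}\psi_x^2-\psi_v^2,\qquad
R_{uv}:=\int_y\psi_y^2h_{yu}h_{yv}-\int_x\psi_x^2\,g_{xu}g_{xv}\,b_x(u,v).
\]
Using $1-g_{xu}g_{xv}=h_{xu}+h_{xv}-h_{xu}h_{xv}$, we find that
\begin{equation}\label{eq:direction}
M'(v)=\mu_v\gamma_v,\qquad M'(uv)=M(uv)(\gamma_u+\gamma_v-R_{uv}).
\end{equation}

For each $y$, let $\E_y$ denote expectation over independent samples from the probability vector $\pi_y(x):=h_{yx}\mu_x\psi_x/(\lambda\psi_y)$. Inside $\E_y$, write $t_x:=\psi_x/\psi_y$. Substituting the definition of $b_x$ gives, with $u,v$ fixed and $x$ random,
\begin{equation}\label{eq:R}
R_{uv}=\int_y\psi_y^2h_{yu}h_{yv}\Big(1-\E_y\big[g_{xu}g_{xv}\min\{t_x,1\}\big]\Big)\ge0 .
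\end{equation}
So for small $s\ge0$ we obtain a system with masses $\mu_v(1+s\gamma_v)$ and with $g_{uv}(1-sR_{uv})$ in place of $g_{uv}$. By~\eqref{eq:direction}, its moment vector is $M+sM'+O(s^2)$. Let $\lambda(s)$ be its spectral radius. It suffices to show that $\lambda'(0)<0$, for then the system lies in $\mathcal X$ for small $s>0$, contradicting the minimality of $F(M)$.

\medskip\noindent\emph{Step 3: the spectral radius decreases.}
The matrix $(h_{uv}\mu_v)$ has right eigenvector $\psi$ and left eigenvector $(\mu_u\psi_u)$. The formula for the derivative of a simple eigenvalue therefore gives
\[
\lambda'(0)\int_y\psi_y^2=\lambda\int_y\gamma_y\psi_y^2+\int_u\int_vg_{uv}R_{uv}\psi_u\psi_v .
\]
Now $\gamma_y=\psi_y^2(\lambda\E_y[t_x]-1)$. Together with~\eqref{eq:R}, this yields
\begin{equation}\label{eq:derivative}
\lambda'(0)\int_y\psi_y^2=\lambda\int_y\psi_y^4\,(\lambda Q_y-1),
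\end{equation}
where, with $u,v,x$ all random,
\[
Q_y:=\E_y\big[t_x+g_{uv}-g_{uv}g_{xu}g_{xv}\min\{t_x,1\}\big].
\]
Let $\sigma_x:=\max\{1-t_x,0\}$, so that $\min\{t_x,1\}=1-\sigma_x$. For $\tau\in[0,1]$ we have $\tau\sigma_x\le\tau^2/4+\sigma_x^2\le\tau/4+\sigma_x^2$. Applying this with $\tau=g_{uv}g_{xu}g_{xv}$ and then using Lemma~\ref{lem:boll}, we get
\begin{equation}\label{eq:Q}
Q_y\le\E_y\big[g_{uv}-\tfrac34g_{uv}g_{xu}g_{xv}\big]+\E_y[t_x+\sigma_x^2]\le\tfrac32+\E_y[t_x-1+\sigma_x^2].
\end{equation}

The last term averages to zero. Indeed, checking the cases $t_x\ge1$ and $t_x<1$ shows that $\psi_y^2(t_x-1+\sigma_x^2)=(\psi_x-\psi_y)\min\{\psi_x,\psi_y\}$. Hence, by antisymmetry,
\[
\int_y\psi_y^4\,\E_y[t_x-1+\sigma_x^2]=\frac1\lambda\int_y\int_xh_{xy}\psi_x\psi_y(\psi_x-\psi_y)\min\{\psi_x,\psi_y\}=0 .
\]
By~\eqref{eq:derivative} and~\eqref{eq:Q}, we conclude that
\[
\lambda'(0)\int_y\psi_y^2\le\lambda\Big(\frac{3\lambda}2-1\Big)\int_y\psi_y^4<0.\qedhere
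\]
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Theorem~\ref{thm:real} produces a random clique whose size varies. The next lemma shows that this does no harm, provided that the masses are not too small and have some room to move.

\begin{lemma}\label{lem:size}
Let $J$ be a graph with conflict matrix $h$, let $0<t\le p\le1$ and let $m:=p|J|$. Suppose that $(\mu,h)$ is realisable whenever $|\mu_v-p|\le t$ for all $v$. If $(m-r)t\ge\sqrt m$, then $J$ has a fractional $K_r$-decomposition.
\end{lemma}

\begin{proof}
Suppose that $w$ satisfies~\eqref{eq:farkas} for $J$, and let $Q(\mu):=\sum_{uv\in E(J)}w(uv)\mu_u\mu_v$. A realisation $S$ of $(\mu,h)$ is a random clique with $\E\,w(S)=Q(\mu)$. Since $Q(p\one)=p^2w(J)<0$, some clique has negative weight, and every such clique has size less than $r<m$.

Among these cliques choose $K$ to maximise $-w(K)/(m-|K|)^2$, and rescale $w$ so that this maximum is $1$. Then every clique $S$ satisfies $w(S)\ge-(m-|S|)^2$. If $(\mu,h)$ has total mass $m$ and is realised by $S$, then $\E|S|=m$ and $\E|S|^2\le m+m^2$. So in this case
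\begin{equation}\label{eq:var}
Q(\mu)\ge-\E(m-|S|)^2\ge-m .
\end{equation}

Let $\rho:=|K|/m<1$ and $\xi:=\one_K-\rho p\one$. The entries of $\xi$ lie in $[-1,1]$ and sum to zero, so~\eqref{eq:var} applies to both vectors $p\one\pm t\xi$. As $Q$ is a quadratic form,
\[
w(K)=Q(\rho p\one+\xi)=\frac{1+\rho t}{2t^2}Q(p\one+t\xi)+\frac{1-\rho t}{2t^2}Q(p\one-t\xi)+\Big(\rho^2-\frac1{t^2}\Big)Q(p\one).
\]
The first two coefficients are positive and sum to $1/t^2$, and the last term is non-negative. Hence $w(K)\ge-m/t^2\ge-(m-r)^2$. But $w(K)=-(m-|K|)^2<-(m-r)^2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Define $c_*$ by~\eqref{eq:cstar}. Theorem~\ref{thm:real} gives $c_*\ge2/3$. For the upper bound, let $2\sqrt2-2<c\le1$, and take two points of mass $1/\sqrt2$ with conflict $\sqrt2c-1$. This system has $\Delta=c$. A realisation would be non-empty with probability $\sqrt2-(2-\sqrt2c)/2>1$, which is impossible. So $c_*\le2\sqrt2-2$. (This is the construction of~\cite{DHLP} in our notation.)

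\medskip
Next, let $0<a<c_*$. Choose $0<\eps\le1/2$ with $(1+\eps)^3a/(1-\eps)<c_*$, and let $r$ be large. We verify the hypothesis of Lemma~\ref{lem:sample} with $k=2$ and $\gamma=1/4$. Let $J$ be a graph with $\big||J|-r^{5/4}\big|\le\eps r^{5/4}$ whose complement has maximum degree at most $(1+\eps)ar^{1/4}$, and let $h$ be its conflict matrix. Put
\[
m:=(1+\eps)r,\qquad p:=m/|J|,\qquad t:=\eps p .
\]
Then $r^{-1/4}\le p\le(1+\eps)r^{-1/4}/(1-\eps)$. If $|\mu_v-p|\le t$ for all $v$, then
\[
\Delta(\mu,h)\le(1+\eps)p\big((1+\eps)ar^{1/4}+1\big)<c_*,
\]
so $(\mu,h)$ is realisable. Also $(m-r)t\ge\eps^2r^{3/4}\ge\sqrt m$. By Lemma~\ref{lem:size}, $J$ has a fractional $K_r$-decomposition.

Lemma~\ref{lem:sample} now shows that every graph $G$ on $n\ge r^2$ vertices with $\delta(G)\ge(1-a/r)n$ has a fractional $K_r$-decomposition. For smaller $n$, replace each vertex by an independent set of size $r^2$. This preserves $\delta(G)/|G|$, and a fractional decomposition of the blow-up projects to a multiple of one of $G$. This proves the second assertion of the theorem, and shows that $\liminf_{r\to\infty}r(1-\delta^*_{K_r})\ge c_*$.

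\medskip
Finally, suppose that $0<c'<c<\limsup_{r\to\infty}r(1-\delta^*_{K_r})$. It remains to show that every system $(\mu,h)$ with $\Delta(\mu,h)\le c'$ is realisable, since this gives $c'\le c_*$. Take a large $r$ with $\delta^*_{K_r}<1-c/r$, and let $n$ be much larger still.

In a set of $n$ vertices choose disjoint subsets $V_v$ of size $\lfloor\mu_vn/r\rfloor$, one for each point $v$ of the system. Starting from the complete graph, delete all edges inside each $V_v$, and delete each edge between $V_u$ and $V_v$ independently with probability $h_{uv}$. By Chernoff's bound, some outcome $G$ has $\delta(G)\ge(1-c/r)n$ and has $(\mu_u\mu_vg_{uv}+o(1))n^2/r^2$ edges between $V_u$ and $V_v$ for all $u\ne v$, where $o(1)\to0$ as $n\to\infty$.

This graph has a fractional $K_r$-decomposition. Choose an $r$-clique $K$ with probability proportional to its weight. Each edge lies in $K$ with probability $\binom r2/e(G)=(1+O(1/r))r^2/n^2$. Each vertex $z$ lies in $K$ with probability $r\,d(z)/(2e(G))=(1+O(1/r))r/n$. Since $K$ meets each $V_v$ at most once, the random set $S:=\{v:K\cap V_v\ne\emptyset\}$ satisfies
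\[
\P(v\in S)=\mu_v+O(1/r)+o(1),\qquad\P(u,v\in S)=\mu_u\mu_vg_{uv}+O(1/r)+o(1).
\]
Let $n\to\infty$ and then $r\to\infty$ along suitable values. The moment vectors of random sets form a closed set, so $(\mu,h)$ is realisable.
\end{proof}

\end{document}
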